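\documentclass[10pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\HS}{{\mathfrak{I}_2}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\title[Large Quasiperiodic Data for Benjamin-Ono]{Almost Periodicity for the Benjamin-Ono Equation with Large Quasiperiodic Data}
\author{Claude}
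\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that real-analytic quasiperiodic data with two frequencies lead to global solutions of the Benjamin-Ono equation that are smooth uniformly in time and almost periodic in time. The data may be arbitrarily large. The ratio of the frequencies must obey an arithmetic condition, which holds for almost every real number and for every quadratic irrational. Without an arithmetic condition the conclusion is false. The proof rests on a localization theorem for the Lax operator that holds at every amplitude.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real solutions of the Benjamin-Ono equation
\begin{equation}\label{BO}\tag{BO}
\frac{d}{dt} q = -Hq'' + 2qq', \qquad \widehat{Hf}(\xi) = -i\sgn(\xi)\hat f(\xi),
\end{equation}
with quasiperiodic initial data $q(0,x) = Q_0(x,\alpha x)$. Here $Q_0$ is a function on $\bbT^2 = (\bbR/2\pi\bbZ)^2$ and $\alpha$ is irrational. Scaling reduces any rationally independent pair of frequencies to this form. The model example is
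\[
q(0,x) = A\cos x + B\cos(\sqrt2\,x).
\]
By a \emph{solution} we mean $q(t,x) = Q(t,x,\alpha x)$, where $Q\in C^0_tH^3(\bbT^2)$ is real and satisfies \eqref{BO}, with $\partial_x$ and $H$ acting on the mode $k \in \bbZ^2$ as they do at the frequency $\xi = k_1+\alpha k_2$. The $L^2$ energy estimate for differences shows that solutions are unique.

For decaying or periodic data, the Lax pair of \eqref{BO} controls solutions for all time. Adapting the method of \cite{KVZ}, Talbut \cite{Talbut} used its perturbation determinant to bound the $H^s$ norms for $-\frac12<s<0$. Well-posedness in this range followed in \cite{GKT} and \cite{KLV}. On the circle, G\'erard and Kappeler \cite{GK} constructed Birkhoff coordinates and deduced that solutions are almost periodic in time.

Much less is known for quasiperiodic data. There are explicit multiphase solutions \cite{SI}, and the Cauchy problem has been studied in \cite{AA}, \cite{Papenburg}, and \cite{Wang}. The difficulty is that the conservation laws involve derivatives only in the direction $(1,\alpha)$. They do not prevent the $L^2(\bbT^2)$ norm from escaping to large $k$ along the line $k_1+\alpha k_2=0$.

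For the Korteweg--de Vries equation, Deift \cite{Deift} asked whether almost periodic data always produce solutions that are almost periodic in time. This is true for small analytic quasiperiodic data with Diophantine frequencies \cite{BDGL}, and false for general almost periodic data \cite{CKV}. The positive result uses the absolutely continuous spectrum of the Lax operator, and large quasiperiodic potentials can create point spectrum \cite{FSW}.

For \eqref{BO} with two frequencies, we answer Deift's question with no restriction on size. Let $M_n/N_n$ be the continued fraction convergents of $\alpha$. Following \cite{AK}, we call $\alpha$ \emph{recurrent Diophantine} if there are $C,\tau\geq1$ and infinitely many $n$ such that
\begin{equation}\label{RDC}
N_{j+1}/N_n \leq C\,(N_j/N_n)^\tau \qquad\text{for all } j\geq n.
\end{equation}
This holds for almost every $\alpha$. It also holds whenever the partial quotients are bounded, as they are for $\sqrt2$.

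\begin{theorem*}
Let $\alpha$ be recurrent Diophantine and let $Q_0:\bbT^2\to\bbR$ be real-analytic. Then \eqref{BO} has a global solution with data $Q_0(x,\alpha x)$. For every $r\geq0$,
\[
\sup_{t\in\bbR}\|Q(t)\|_{H^r(\bbT^2)}<\infty,
\]
and $t\mapsto Q(t)\in H^r(\bbT^2)$ is almost periodic. In particular, $q$ and all of its derivatives are Bohr almost periodic functions of $(t,x)\in\bbR^2$.
\end{theorem*}

This is Theorem~\ref{main} below. Proposition~\ref{generic} shows that almost periodicity fails for a Baire generic pair $(Q_0,\alpha)$, so some arithmetic hypothesis is needed. Our argument does not treat three or more frequencies.

Let us describe the method. In Fourier variables the Lax operator acts on the lattice half-plane $k_1+\alpha k_2\geq0$. We regard it as a one-dimensional operator in the variable $k_2$, and we prove that its eigenfunctions, for all sufficiently high convergents of $\alpha$, are uniformly localized in $k_2$. The source of the localization is a level repulsion found in \cite{GK}: for a potential of period $2\pi N$, of any size, the eigenvalues are at least $1/N$ apart.

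In section 2 we show that this repulsion rules out ballistic motion in $k_2$, uniformly in the energy. This supplies the small parameter that the data lack. In section 3 a multiscale induction converts it into exponential localization. In section 4 we insert the localized eigenbasis into G\'erard's explicit formula \cite{Gerard} for the periodic approximations, and obtain expansions that are uniform in time and in the period.

The half-plane operator resembles a discrete Schr\"odinger operator with a sawtooth potential. For those, Jitomirskaya and Kachkovskiy \cite{JK} proved localization at all couplings, and their theorem suggested ours. Their proof uses $2\times2$ transfer matrices and positivity of the Lyapunov exponent at almost every energy. Here the operator has infinite width and we need every energy, so we argue differently. We measure transport by the response of eigenvalues to a twisted boundary condition, an idea of Edwards and Thouless \cite{ET}. The induction in section 3 is a deterministic relative of the multiscale analysis in \cite{FSW}.

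\subsection{Notation and Preliminaries}

We fix $Q_0$ and $\alpha$ as in the theorem, so $|\hat Q_0(k)|\lesssim e^{-c|k|}$. Implicit constants, and constants called $c$ or $C$, may depend on $Q_0$ and $\alpha$. Inner products are linear in the second slot, $\langle a\rangle=(1+a^2)^{1/2}$, and $\HS$ is the Hilbert-Schmidt class.

We use the standard facts that $N_{j+2}\geq2N_j$, and that $|\beta-M_j/N_j|\leq N_j^{-2}$ when $\beta$ is $\alpha$ or a later convergent. An index $n$ satisfying \eqref{RDC} is called \emph{good}. For good $n$ we have $N_{n+J}\lesssim_J N_n$. To see that \eqref{RDC} holds for almost every $\alpha$, note that $N_{n+j}/N_n$ is within a factor 2 of the $j$th denominator of the $n$th Gauss iterate of $\alpha$. Now apply Poincar\'e recurrence to the sets $\{N_{j+1}\leq CN_j^2 \text{ for all } j\}$, whose union has full measure.

Give $\bbR/2\pi N\bbZ$ its normalized measure, and let $\hat u(n)$ be the coefficient of $e^{inx/N}$ in $u$. Let $C_+$ be the projection onto the modes $n\geq0$, and let $S$ be multiplication by $e^{ix/N}$ on the range of $C_+$. For smooth real $u$, the Lax operator $L=-i\partial_x-C_+uC_+$ on this range has compact resolvent and satisfies $S^*LS=L+1/N$. The range of $S$ has codimension one, so the min-max principle gives the repulsion inequality of \cite{GK}:
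\begin{equation}\label{spacing}
\lambda_{j+1}\geq\lambda_j+1/N .
\end{equation}
The periodic solution $q$ with data $u$ is global and smooth \cite{ABFS}. After scaling and time reversal, the formula of \cite{Gerard} reads
\begin{equation}\label{explicit}
\hat q(t,n)=\langle 1,\cU^nC_+u\rangle\quad(n\geq0),\qquad \cU=e^{-it(2L+1/N)/N}S^* .
\end{equation}

For $\beta,s\in\bbR$ put $\Omega(\beta,s)=\{k\in\bbZ^2:k_1+\beta k_2+s\geq0\}$, and define a self-adjoint operator $\cL=\cL(\beta,s)$ on $\ell^2(\Omega(\beta,s))$ by
\[
(\cL g)(k)=(k_1+\beta k_2+s)g(k)-\sum_{k'\in\Omega(\beta,s)}\hat Q_0(k-k')g(k').
\]
Let $Y$ be multiplication by $k_2$. The set $\{k_2=y\}$ is called \emph{column $y$}, and $\one_y$ is the projection onto it. Translation by $k$ carries $\cL(\beta,s+k_1+\beta k_2)$ to $\cL(\beta,s)$ and column 0 to column $k_2$. We refer to this as \emph{covariance}.

The velocity $V=i[\cL,Y]$ and the commutator $[V,Y]$ are bounded uniformly in $\beta$ and $s$. We write $X(t)=e^{it\cL}Xe^{-it\cL}$ and $X_T=T^{-1}\int_0^\infty e^{-t/T}X(t)\,dt$. Then
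\begin{equation}\label{abel}
i[\cL,X_T]=(X_T-X)/T,\qquad \|[Y,e^{it\cL}]\|\lesssim|t| .
\end{equation}

Suppose $\beta=M/N$ in lowest terms, and write $s=a/N+s'$ with $a \in \bbZ$ and $0\leq s'<1/N$. Let $L_\theta$ be the Lax operator of the $2\pi N$-periodic function $Q_0(x,\theta+\beta x)$, and set
\[
(\pi_\theta g)(x)=\sum_k g(k)e^{ik_2\theta}e^{i(k_1N+k_2M+a)x/N}.
\]
Writing $\avg$ for the mean over $\theta\in\bbT$, we have $\avg\|\pi_\theta g\|^2=\|g\|^2$. The map $\pi_\theta$ carries $\cL$ to $L_\theta+s'$ and $V$ to $-\partial_\theta L_\theta$. Column 0 corresponds to the modes $n\equiv a$ modulo $N$. Thus an operator $X$ built from $\cL$ and $V$, with fibers $X_\theta$, satisfies
\begin{equation}\label{fiber-trace}
\sum_{a=0}^{N-1}\|X\one_0\|_\HS^2\Big|_{s=a/N+s'}=\avg\|X_\theta\|_\HS^2 .
\end{equation}
The map $\pi_0$ is isometric on any $N$ consecutive columns. So if $g$ is supported in an interval of columns of length at most $N/10$, the decay of $\hat Q_0$ gives
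\begin{equation}\label{fold}
\|(L_0+s'-E)\pi_0g\|\leq\|(\cL-E)g\|+Ce^{-cN}\|g\| .
\end{equation}
This yields a local form of \eqref{spacing}.

\begin{lemma}\label{repulsion}
Let $M/N$ be in lowest terms with $N$ large, let $|\beta-M/N|\leq N^{-2}$, and let $s,E\in\bbR$. There is no two-dimensional space of vectors, supported in one interval of columns of length $N/10$, on which $\|(\cL(\beta,s)-E)g\|\leq\frac1{4N}\|g\|$.
\end{lemma}

\begin{proof}
By covariance we may assume $|Y|\leq N/20+1$ on the interval. If $k\neq0$ and $|k_2|<N$, then $|k_1+k_2M/N|\geq1/N>|k_2|N^{-2}$. So $k_1+\beta k_2$ and $k_1+k_2M/N$ order the sites with $|k_2|<N/2$ in the same way. Hence $\Omega(\beta,s)$ agrees on those columns with some $\Omega(M/N,\tilde s)$. On our vectors, the two operators differ by a constant, by $(\beta-M/N)Y$, and by $O(e^{-cN})$. By \eqref{fold}, there would be $E'$ and a two-dimensional space on whose unit sphere $\|(L_0-E')g\|<\frac1{2N}$. This contradicts \eqref{spacing}.
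\end{proof}

\section{Absence of Ballistic Motion}

The goal of this section is to show that
\[
v:=\inf_{T>0}\,\sup_{s}\|V_T\|\qquad(\beta=\alpha)
\]
vanishes. Given $E\in\bbR$ and a length $\ell\geq1$, we localize the energy with $R=(\ell(\cL-E)-i)^{-1}$. For all $\beta$,
\begin{equation}\label{wegner}
\int_0^1\|R\one_0\|_\HS^2\,ds\leq\pi/\ell .
\end{equation}
For rational $\beta$ this follows from \eqref{fiber-trace}, because the intervals $(\lambda_j,\lambda_j+1/N)$ are disjoint. For irrational $\beta$ it then follows from Fatou's lemma, since the resolvents of the rational approximations converge strongly whenever $s\notin\bbZ+\beta\bbZ$.

We first compare $\alpha$ with one of its convergents $M/N$. Let
\[
\cG=\{s\in[0,1]:\dist(Ns,\bbZ)\geq\tfrac14\}.
\]
For $s\in\cG$, the sets $\Omega(\alpha,s)$ and $\Omega(M/N,s)$ agree on the columns $|y|<N/4$.

\begin{lemma}\label{compare}
Let $s\in\cG$, and let $\cL,\cL'$ be $\cL(\alpha,s)$ and $\cL(M/N,s)$ in either order. Let $T>0$, $1\leq\ell\leq N/16$, and $\omega=(T+\ell)^2N^{-2}+N^{-1}$. There is a contraction $\chi$, depending only on $N$, such that every $e$ supported in $|Y|\leq2\ell$ satisfies
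\[
\|V_T'e-\chi V_Te\|\lesssim\omega\|e\|,\qquad \|V_T'R'e-\chi V_TRe\|\lesssim\omega\|e\| .
\]
If $e$ is supported in column 0, the last $\|e\|$ may be replaced by $\|Re\|$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function of $Y/N$ with values in $[0,1]$, equal to 1 for $|Y|\leq N/8$ and supported in $|Y|<N/4$. Then $\cL'\chi-\chi\cL$ consists of $\pm(\alpha-M/N)Y\chi$ and a compression of the commutator of $\chi$ with convolution by $\hat Q_0$. Since $|\chi(y+h)-\chi(y)|\lesssim|h|(|y|+|h|)N^{-2}$, we get
\[
\|(\cL'\chi-\chi\cL)g\|\lesssim N^{-2}\|\langle Y\rangle g\|.
\]
Similarly $\|V'\chi-\chi V\|\lesssim N^{-1}$. Duhamel's formula, \eqref{abel}, and the resolvent identity give
\begin{align*}
\|(V'(t)\chi-\chi V(t))g\|&\lesssim |t|N^{-2}\big(\|\langle Y\rangle g\|+|t|\|g\|\big)+N^{-1}\|g\|,\\
\|(R'\chi-\chi R)e\|&\lesssim\ell N^{-2}\|\langle Y\rangle Re\| .
\end{align*}
Use the first bound with $g=e$ and with $g=Re$, and average in $t$. The claims follow because $\chi e=e$ and $\|YRe\|\leq\|RYe\|+\ell\|RVRe\|$.
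\end{proof}

The next lemma is the key step. At each energy, it finds regularly spaced locations from which every wave packet moves slowly.

\begin{lemma}\label{slow}
For each $0<\eps\leq\frac14$ there is $K\geq2$ with the following property. Let $\beta=\alpha$, let $\ell=N_n$ with $n$ good, and let $E\in\bbR$. Then there is $T\in[\ell,K\ell]$ such that, for every $s$, every interval of length $K\ell$ contains an integer $y$ with
\[
\|V_TR\,\one_{|Y-y|\leq2\ell}\|\lesssim\eps .
\]
\end{lemma}

\begin{proof}
We first choose a scale. On covariant families of operators consider the norm
\[
\Big(\int_0^1\|X\one_0\|_\HS^2\,ds\Big)^{1/2}=\Big(\sum_y\int_0^1\|\one_yX\one_0\|_\HS^2\,ds\Big)^{1/2}.
\]
By covariance it is invariant under adjoints. Hence it is invariant under multiplication by $e^{it\cL}$ on either side, and $t\mapsto V(t)R$ is the orbit of a unitary group. By \eqref{wegner}, its spectral measure has mass $O(1/\ell)$. In this spectral representation, with variable $\nu$, the operator $W_j=V_{\eps N_j}-V_{\eps^2N_j}$ corresponds to the multiplier $w(N_j\nu)$, where
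\[
w(x)=\frac1{1-i\eps x}-\frac1{1-i\eps^2x}.
\]
The $N_j$ grow geometrically, so $\sum_j|w(N_j\nu)|^2\lesssim_\eps1$. By the pigeonhole principle, there is $j\leq n+J(\eps)$ with $N_j\geq\eps^{-2}\ell$ and
\[
\int_0^1\|W_jR\one_0\|_\HS^2\,ds\leq\eps^4/\ell .
\]
Put $N=N_j$, $M=M_j$, $T=\eps N$, and $W=W_j$, and let primes on operators refer to $\beta=M/N$. Lemma~\ref{compare} applies with $\omega\lesssim\eps^2$. Together with \eqref{wegner} it gives
\begin{equation}\label{W-small}
\int_\cG\|W'R'\one_0\|_\HS^2\,ds\lesssim\eps^4/\ell .
\end{equation}

Next we work in the fibers. Let $\lambda_i(\theta)$ and $f_i(\theta)$ be the eigenvalues and normalized eigenfunctions of $L_\theta$. Put $V_{li}=\langle f_l,(\partial_\theta L_\theta)f_i\rangle$ and $x_{li}=N|\lambda_l-\lambda_i|$. By \eqref{spacing}, $x_{li}\geq1$ for $l\neq i$. As $|w(x)|\geq\eps/4$ for $1\leq|x|\leq\eps^{-2}$, we have
\[
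o_i:=\sum_{l\neq i,\ x_{li}\leq\eps^{-2}}|V_{li}|^2\leq16\eps^{-2}\|W'_\theta f_i\|^2 .
\]
Since $\sum_l|V_{li}|^2\lesssim1$, we also have $\|(V_T')_\theta f_i\|^2\leq|V_{ii}|^2+o_i+C\eps^2$.

It remains to bound $V_{ii}=\partial_\theta\lambda_i$. Translating $x$ by $2\pi$ shifts $\theta$ by $2\pi M/N$, so $\lambda_i$ has period $2\pi/N$. Hence $\sup|\partial_\theta\lambda_i|\leq\frac{2\pi}N\avg|\partial_\theta^2\lambda_i|$. Perturbation theory gives
\[
\partial_\theta^2\lambda_i=\langle f_i,(\partial_\theta^2L_\theta)f_i\rangle+2\sum_{l\neq i}\frac{|V_{li}|^2}{\lambda_i-\lambda_l}.
\]
Therefore $|V_{ii}|^2\lesssim|V_{ii}|\lesssim N^{-1}+\avg o_i+\eps^2$, and altogether
\[
\avg\|(V_T')_\theta f_i\|^2\lesssim\eps^{-2}\avg\|W'_\theta f_i\|^2+\eps^2 .
\]
The oscillation of $\lambda_i$ is $O(1/N)$, so the weight $\langle\ell(\lambda_i+s'-E)\rangle^{-2}$ varies with $\theta$ by at most a bounded factor. We insert this weight, sum in $i$, and integrate in $s'$. By \eqref{fiber-trace}, \eqref{wegner}, and \eqref{W-small},
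\[
\int_\cG\|V_T'R'\one_0\|_\HS^2\,ds\lesssim\eps^2/\ell .
\]

Finally we return to $\alpha$. The set $\cG$ is invariant under translation by $M/N$ modulo 1, so by covariance the last bound holds for every column. Summing over columns, we find $s_0\in\cG$ for which $\|V_T'R'\one_{|Y|\leq2\ell}\|\lesssim\eps$. Let $I$ be the component of $\cG$ containing $s_0$; it has length $1/(2N)$. As $s$ varies in $I$, the operator $V_T'$ does not change and $R'$ changes by $O(\ell/N)$. By Lemma~\ref{compare}, $\|V_TR\one_{|Y|\leq2\ell}\|\lesssim\eps$ for all $s\in I$.

Any $N_{j+6}$ consecutive points $s+y\alpha$ leave gaps modulo 1 of length at most $3/N_{j+6}<|I|$, so one of them lies in $I$. Since $n$ is good, $N_{j+6}\lesssim_\eps\ell$. Covariance completes the proof.
\end{proof}

To cut an approximate eigenfunction into wave packets, we use a corrected cutoff. Given $T_0>0$ and a real $\phi\in C_c^\infty(\bbR)$, write
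\[
\phi_y=\phi\big(\tfrac{Y-y}\ell\big),\qquad\phi_y'=\phi'\big(\tfrac{Y-y}\ell\big),\qquad J_y=\phi_y+\ell^{-1}T_0\,\phi_y'V_{T_0}.
\]

\begin{lemma}\label{corrector}
Uniformly in $\beta$ and $s$,
\[
[\cL,J_y]f=-i\ell^{-1}\phi_y'V_{T_0}f+O_{T_0,\phi}(\ell^{-2}\|f\|),\qquad[V_{T_0},\phi_y]f=O_{T_0,\phi}(\ell^{-1}\|f\|).
\]
These bounds hold for each $y$, and also in the norm of $L^2(\bbR,dy/\ell;\ell^2(\Omega))$.
\end{lemma}

\begin{proof}
Taylor's formula gives $[\cL,e^{i\kappa Y}]=\kappa e^{i\kappa Y}V+O(\kappa^2)$, and \eqref{abel} gives $[V_{T_0},e^{i\kappa Y}]=O_{T_0}(|\kappa|)$. We use Fourier inversion for fixed $y$, and Plancherel's theorem for the $L^2$ norm in $y$. In either sense this proves the second claim, together with $[\cL,\phi_y]=-i\ell^{-1}\phi_y'V+O(\ell^{-2})$ and $[\cL,\phi_y']=O(\ell^{-1})$. The first claim follows, since $T_0[\cL,V_{T_0}]=-i(V_{T_0}-V)$.
\end{proof}

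\begin{theorem}\label{no-ballistic}
We have $v=0$.
\end{theorem}

\begin{proof}
Suppose $v>0$. We will show that a state of maximal speed cannot avoid the slow locations. Fix $\eps$, and take $K$ from Lemma~\ref{slow}. Let $\delta>0$ be small, and choose $T_0$ with $\sup_s\|V_{T_0}\|\leq v+\delta^2$. Then let $\ell=N_n$ with $n$ good and large in terms of $T_0$ and $\delta$.

We first construct the state. Take a real $\psi\in C_c^\infty(-1,1)$ with $\int\psi^2=1$, and put $\psi_E=\psi(\ell^2(\cL-E))$. The operator $\bar V=\int\psi_EV\psi_E\,\ell^2dE$ is the average of $V(t)$ against a Schwartz probability density. By \eqref{abel}, $\|V_T\|\leq\|\bar V\|+O(\ell^2/T)$ for every $T$, so $\sup_s\|\bar V\|\geq v$. Since $\int\psi_E^2\,\ell^2dE=1$, there are $s$, $E$, and a unit vector $f$ with
\[
\|(\cL-E)f\|\leq\ell^{-2},\qquad|\langle f,Vf\rangle|\geq v-\delta^2 .
\]
By \eqref{abel}, $|\langle f,V_{T_0}f\rangle|\geq v-2\delta^2$. This nearly attains the norm of $V_{T_0}$. Expanding the square gives $\|(V_{T_0}-u)f\|\lesssim\delta$ for one of the two choices $u=\pm v$.

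Let $\phi\geq0$ be smooth, supported in $[-1,1]$, and positive on $[-\frac12,\frac12]$, with $\int\phi^2=1$. Put $\Psi(y)=J_yf$ and $\mu(y)=\|\phi_yf\|$. Errors below are measured in $L^2(dy/\ell)$, where $\mu$ has norm 1. By Lemma~\ref{corrector},
\begin{equation}\label{packets}
\Psi=\phi_yf+O(\delta),\qquad V_{T_0}\Psi=u\Psi+O(\delta),\qquad\ell(\cL-E)\Psi=-iu\phi_y'f+O(\delta).
\end{equation}
Thus $(\cL-E-iu\partial_y)\Psi=O(\delta/\ell)$, and so
\begin{equation}\label{transport}
e^{-it(\cL-E)}\Psi=\Psi(\cdot+ut)+O(\delta|t|/\ell).
\end{equation}
Take $T$ from Lemma~\ref{slow}. By \eqref{abel}, $V_T=(V_{T_0})_T+O(T_0/T)$. So \eqref{packets} and \eqref{transport} imply
\begin{equation}\label{fast}
V_T\Psi=u\Psi+O_K(\delta),\qquad\mu(\cdot+h)=\mu+O_{K,v}(\delta)\quad\text{for }|h|\leq K\ell .
\end{equation}

Let $Z$ be the set of real numbers within $\ell$ of one of the integers given by Lemma~\ref{slow}. Every interval of length $K\ell$ meets $Z$ in measure at least $\ell$. Averaging the second relation in \eqref{fast} over $0\leq h\leq K\ell$ gives
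\[
\|\mu\|_{L^2(Z)}^2\geq K^{-1}-O_{K,v}(\delta).
\]
On the other hand, \eqref{packets} gives $\Psi=-iR(\phi_y+u\phi_y')f+O(\delta)$, and for $y\in Z$ we have
\[
\|V_TR(\phi_y+u\phi_y')f\|\lesssim\eps\big(\mu(y-\ell/2)+\mu(y+\ell/2)\big).
\]
With \eqref{fast} this yields $v\|\mu\|_{L^2(Z)}\leq C\eps\|\mu\|_{L^2(Z)}+O_{K,v}(\delta)$. Letting $\delta\to0$, we obtain $v\leq C\eps$. As $\eps$ was arbitrary, this is a contradiction.
\end{proof}

\section{Localization of the Eigenfunctions}

From now on $m$ is large, $M/N=M_m/N_m$, and $L$ is the Lax operator of $Q_0(x,Mx/N)$. Its eigenvalues are $\lambda_j$ and its normalized eigenfunctions are $f_j$. All constants are independent of $m$.

Let $\rho$ be the inverse of $M$ modulo $N$. We assign the mode $n=k_1N+k_2M$ to the column $n\rho=k_2\in\bbZ/N\bbZ$, so that $S$ shifts columns by $\rho$. For $y\in\bbZ/N\bbZ$, we write $|y|$ for its distance to 0.

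\begin{theorem}\label{localization}
Each $f_j$ has a center $y_j\in\bbZ/N\bbZ$ such that $\|\one_yf_j\|\lesssim e^{-c|y-y_j|}$. The constants do not depend on $j$.
\end{theorem}

\begin{proof}
We choose the parameters in the following order. First $\Lambda$ is large, and then $\delta$ is small compared with $1/\Lambda$. Theorem~\ref{no-ballistic} provides $T_0$ with $\sup_s\|V_{T_0}\|\leq\delta$ for $\beta=\alpha$. Next $n$ is a large good index and $b=N_n/\Lambda$. Finally $m$ is large in terms of $n$. Until the end of the proof, implicit constants do not depend on these choices.

Let $f$ be one of the $f_j$, with eigenvalue $\lambda$. Its lift $\tilde f(k)=\hat f(k_1N+k_2M)$ solves $\cL\tilde f=\lambda\tilde f$, where $\cL=\cL(M/N,0)$. The function
\[
F(y)=\|\one_{|Y-y|\leq b}\tilde f\|,\qquad y\in\bbZ,
\]
is $N$-periodic and at most 1. Call $p\in\bbZ$ a \emph{$\gamma$-peak} if $F(y)\leq e^{\gamma|y-p|}F(p)$ for all $y$. By maximizing $F(p)e^{-\gamma|y-p|}$ over $p$, we see that
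\begin{equation}\label{dominate}
\text{for each $y$ there is a $\gamma$-peak $p$ with }F(y)\leq F(p)e^{-\gamma|y-p|}.
\end{equation}
For $j\geq n$ set $x_j=N_j/b\geq\Lambda$, and define $\gamma_n=1/b$ and $\gamma_{j+1}=\gamma_j-x_j^{-1/2}/b$. As $\Lambda$ is large, every $\gamma_j$ is at least $1/(2b)$. We claim that for $n\leq j\leq m$,
\begin{equation}\label{claim}
\text{no two $\gamma_j$-peaks satisfy }5b<|p-p'|\leq N_j/20 .
\end{equation}

Consider first $j=n$. Let $p$ be a $\gamma_n$-peak, and put $h=\one_{|Y-p|\leq4b}\tilde f$. The peak condition and the decay of $\hat Q_0$ give
\[
\|h\|+\|(\cL-\lambda)h\|\lesssim F(p),\qquad\|\one_{|Y-p|\leq3b}(\cL-\lambda)h\|\lesssim e^{-cb}F(p).
\]
We also have $\|V_{T_0}h\|\leq2\delta\|h\|$. To see this, translate $p$ to 0. Changing $s'$ only adds a constant to $\cL(M/N,s)$, so we may assume $s\in\cG$ and apply Lemma~\ref{compare}.

Let $g=J_ph$, where $\ell=b$ and $\phi$ is supported in $[-2,2]$ with $\phi=1$ on $[-1,1]$. Then $\|g\|\geq F(p)$. The second part of Lemma~\ref{corrector}, applied to $\phi'$, gives $\|J_p\one_{|Y-p|>3b}\|\lesssim_{T_0}b^{-2}$. The first part now gives
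\[
\|(\cL-\lambda)g\|\leq\big(C\delta b^{-1}+O_{T_0}(b^{-2})\big)F(p)\leq\tfrac1{8N_n}\|g\|.
\]
Two peaks violating \eqref{claim} would give two such vectors, with disjoint supports inside an interval of length $N_n/10$. This contradicts Lemma~\ref{repulsion}.

Now assume \eqref{claim} for some $j\leq m$. Let $p$ be a $\gamma_{j+1}$-peak, so that it is also a $\gamma_j$-peak. Given $y$, take a $\gamma_j$-peak $p'$ as in \eqref{dominate}. Either $|p'-p|\leq5b$ or $|p'-p|>N_j/20$. Using $F(p')\leq e^{\gamma_{j+1}|p'-p|}F(p)$ in both cases, we get
\[
F(y)\lesssim\Big(e^{-|y-p|/2b}+e^{-\sqrt{x_j}/20+|y-p|/b}\Big)F(p).
\]
Put $r=b\sqrt{x_j}/40$. It follows that
\[
F(y)\lesssim e^{-\sqrt{x_j}/80+d/b}F(p),\qquad d=\big||y-p|-r\big| .
\]
Let $\chi$ equal 1 for $|y-p|\leq r$, vanish for $|y-p|\geq r+b$, and be linear in between. The difference $\chi(y+k_2)-\chi(y)$ has size at most $|k_2|/b$, and it vanishes unless $d\leq b+|k_2|$. So $g=\chi(Y)\tilde f$ satisfies $\|g\|\geq F(p)$ and
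\[
\|(\cL-\lambda)g\|\lesssim b^{-1}e^{-\sqrt{x_j}/80}F(p)\sum_k|\hat Q_0(k)|\,|k_2|\,e^{2|k_2|/b}\lesssim b^{-1}e^{-\sqrt{x_j}/80}\|g\| .
\]
By \eqref{RDC}, $x_{j+1}\lesssim x_j^\tau$. As $\Lambda$ is large, we conclude that
\begin{equation}\label{quasimode}
\|(\cL-\lambda)g\|\leq\tfrac1{8N_{j+1}}\|g\|,\qquad g\text{ is supported in }|Y-p|\leq N_j/50 .
\end{equation}

If $j<m$, then \eqref{quasimode} and Lemma~\ref{repulsion} exclude two $\gamma_{j+1}$-peaks whose distance lies in $(N_j/20,N_{j+1}/20]$. This proves \eqref{claim} for $j+1$. If $j=m$, then \eqref{quasimode}, \eqref{fold}, and \eqref{spacing} exclude two $\gamma_{m+1}$-peaks whose distance modulo $N$ exceeds $N/20$. So by \eqref{claim} and periodicity, all $\gamma_{m+1}$-peaks lie within $5b$ of one point modulo $N$. The theorem follows from \eqref{dominate}, with $c=1/(2b)$.
\end{proof}

\begin{corollary}\label{separation}
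For $i\neq j$, we have $|\lambda_i-\lambda_j|\gtrsim(1+|y_i-y_j|)^{-\tau}$.
\end{corollary}

\begin{proof}
Let $l$ be the least index with $N_l\geq100|y_i-y_j|+C$, where $C$ is large. By \eqref{RDC}, $N_l\lesssim(1+|y_i-y_j|)^\tau$. If $l\geq m$, use \eqref{spacing}. Otherwise, restrict the lifts of $f_i$ and $f_j$ to an interval of length $N_l/10$ centered at $y_i$. Up to errors $O(e^{-cN_l})$, the restrictions are orthonormal and satisfy their eigenvalue equations. So Lemma~\ref{repulsion} gives $|\lambda_i-\lambda_j|\geq1/(8N_l)$.
\end{proof}

\section{Control of Norms and Almost Periodicity}

In the basis $(f_j)$, time enters \eqref{explicit} only through unimodular factors. We therefore estimate the matrix $S_{ji}=\langle f_j,S^*f_i\rangle$. The relevant powers $n$ are of order $N$, so we cannot afford to lose a constant factor at each step.

Each vector $L^a1$ is the image under $\pi_0$ of a sequence that is $O_a(e^{-c|k|})$. From $S^*LS=L+1/N$ and $SS^*g=g-\langle1,g\rangle1$, we have
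\begin{equation}\label{commute}
(L+1/N)S^*g=S^*Lg-\langle1,g\rangle S^*L1 .
\end{equation}
In particular $\|L^aS^*L1\|\lesssim_a1$. Taking geometric means of these bounds with those from Theorem~\ref{localization}, we find $c>0$ such that
\begin{equation}\label{coefficients}
|\langle f_j,L^a1\rangle|\lesssim_a\langle\lambda_j\rangle^{-4}e^{-c|y_j|},\qquad|\langle f_j,S^*L1\rangle|\lesssim\langle\lambda_j\rangle^{-4}e^{-c|y_j+\rho|},
\end{equation}
and, for all $d\geq0$,
\begin{equation}\label{overlap}
|\langle f_j,(S^*)^df_i\rangle|\lesssim e^{-c|y_j+d\rho-y_i|}.
\end{equation}
We fix this $c$ and put $\eta=c/20$. By Corollary~\ref{separation}, eigenvalues with a common center are uniformly separated. We use this whenever we sum over $j$.

\begin{lemma}\label{one-step}
There are constants $D$ and $C_0$, and an index $i^+$ for each $i$ with $|y_i|\geq D$, such that for every $i$
\begin{equation}\label{jump}
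\sum_{j\neq i^+}|S_{ji}|^{1/2}e^{\eta|y_j+\rho|}\lesssim e^{-\eta|y_i|}.
\end{equation}
No term is omitted when $|y_i|<D$. Moreover, if $i_{r+1}=i_r^+$ for $0\leq r<d$, then
\begin{equation}\label{drift}
|y_{i_d}+d\rho-y_{i_0}|\leq C_0(1+d/N).
\end{equation}
\end{lemma}

\begin{proof}
Fix $i$, and put $\Delta_j=|y_i|+|y_j+\rho|$ and $\nu_j=|\lambda_j+1/N-\lambda_i|$. By \eqref{commute} and \eqref{coefficients},
\[
\nu_j|S_{ji}|\lesssim\langle\lambda_j\rangle^{-4}e^{-c\Delta_j}.
\]
So the indices with $\nu_j\geq e^{-c\Delta_j/2}$ contribute $O(e^{-\eta|y_i|})$ to \eqref{jump}. Among the others, boundedly many have any given center. Those with $|y_j+\rho-y_i|\geq|y_i|/2$ satisfy $|S_{ji}|\lesssim e^{-c\Delta_j/5}$ by \eqref{overlap}, so they also contribute $O(e^{-\eta|y_i|})$.

If $|y_i|<D$, the remaining indices contribute $O_D(1)$. Suppose $|y_i|\geq D$. Two remaining indices would have centers within $|y_i|$ of each other and eigenvalues within $2e^{-c|y_i|/2}$. For large $D$ this contradicts Corollary~\ref{separation}. Since $\|S^*f_i\|^2=1-|\langle1,f_i\rangle|^2$ is close to 1, exactly one index remains, and we call it $i^+$. With a constant independent of $D$,
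\[
\min_{|z|=1}\|S^*f_i-zf_{i^+}\|\lesssim e^{-\eta|y_i|}.
\]

Choose $C_0$ so that the left side of \eqref{overlap} is less than $\frac12$ whenever $|y_j+d\rho-y_i|>C_0$. We show by induction on $d\leq N$ that the left side of \eqref{drift} is at most $C_0$. The residues $r\rho$ with $0\leq r<d$ are distinct. So, by the inductive hypothesis, each column occurs at most $2C_0+1$ times among the corresponding $y_{i_r}$. Therefore
\[
\min_{|z|=1}\|(S^*)^df_{i_0}-zf_{i_d}\|\lesssim(2C_0+1)\sum_{|y|\geq D}e^{-\eta|y|}.
\]
For large $D$ the left side is at most $\frac12$, which closes the induction. For $d>N$, divide the sequence into pieces of length at most $N$.
\end{proof}

\begin{lemma}\label{expansion}
There is $\sigma>0$ such that for all integers $a,a',n\geq0$,
\[
\langle L^a1,\cU^nL^{a'}1\rangle=\sum_lc_le^{it\omega_l},\qquad\sum_l|c_l|^{1/2}\lesssim_{a,a'}e^{\sigma n/N-\eta|n\rho|/2},
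\]
where the $c_l$ and the real numbers $\omega_l$ do not depend on $t$.
\end{lemma}

\begin{proof}
Expanding in the eigenbasis gives one exponential for each path $(i_0,\dots,i_n)$, with coefficient
\[
\langle L^a1,f_{i_n}\rangle\,S_{i_ni_{n-1}}\cdots S_{i_1i_0}\,\langle f_{i_0},L^{a'}1\rangle .
\]
Call step $r$ \emph{free} if $i_r=i_{r-1}^+$, and a \emph{jump} otherwise. At free steps we use $|S_{ji}|\leq1$.

Fix the jump times $r_1<\dots<r_p$. Put $r_0=1$, $r_{p+1}=n+1$, and $d_l=r_{l+1}-r_l$. Thus $d_0\geq0$, the other $d_l$ are positive, and $\sum d_l=n$. The path is determined by $i_0,i_{r_1},\dots,i_{r_p}$. Put $z_0=y_{i_0}$, and $z_l=y_{i_{r_l}}+\rho$ for $l\geq1$. By \eqref{drift}, the index $i=i_{r_{l+1}-1}$ satisfies
\[
e^{-\eta|y_i|}\lesssim e^{\eta|z_l|}\,e^{-\eta|d_l\rho|+Cd_l/N}.
\]
We sum over $i_{r_p},\dots,i_{r_1},i_0$ in this order, using \eqref{jump} at the jumps and \eqref{coefficients} at the two ends. These paths contribute at most
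\[
C_{a,a'}\prod_{l=0}^pCe^{-\eta|d_l\rho|+Cd_l/N}\leq C_{a,a'}\,e^{\sigma n/N-\eta|n\rho|/2}\prod_{l=0}^p\kappa(d_l),
\]
where $\kappa(d)=Ce^{-\eta|d\rho|/2-(\sigma-C)d/N}$.

It remains to choose $\sigma$ so that $\sum_{d\geq1}\kappa(d)\leq\frac12$ for all large $m$; then the sum over $p$ and the $d_l$ is bounded. Write $d/N=k_1+k_2M/N>0$ with $|k_2|=|d\rho|$. For $\sigma\geq C+1$, the terms with $|k_2|$ larger than a suitable constant sum to at most $\frac14$. For each of the remaining $k_2$, the least positive value of $k_1+k_2M/N$ is bounded below as $m\to\infty$, because $\alpha$ is irrational. So these terms sum to at most $\frac14$ when $\sigma$ is large.
\end{proof}

This controls the modes for which $|k_2|$ is much larger than the frequency $n/N$. For the other modes we use a hierarchy of energy estimates.

\begin{lemma}\label{high}
For all integers $p,n\geq1$ and all $t$, we have $\|\cU^nL1\|^2\lesssim_p(N/n)^p$.
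\end{lemma}

\begin{proof}
Let $g_0$ be smooth, and put $g_r=\cU^rg_0$ and $I_n=N^{-1}\sum_{r=1}^n\|g_r\|^2$. We have $\|g_{r+1}\|^2=\|g_r\|^2-|\langle1,g_r\rangle|^2$. So the norms decrease, and $\sum_r|\langle1,g_r\rangle|^2\leq\|g_0\|^2$.

Since $\cU^*$ is an isometry, Lemma~\ref{expansion} bounds the Gram matrix of the vectors $(\cU^*)^rL^a1$, $0\leq r<N$, by $C_ae^{-\eta|(r-r')\rho|}$. By Schur's test, $\sum_{r<N}|\langle L^a1,g_r\rangle|^2\lesssim_a\|g_0\|^2$. Applying this to successive blocks of $N$ steps gives
\begin{equation}\label{smoothing}
\sum_{r<n}|\langle L^a1,g_r\rangle|^2\lesssim_a\|g_0\|^2+I_n .
\end{equation}

Let $B=L+1+\|Q_0\|_{L^\infty}\geq1$ and $\cE_p(g)=\langle g,B^pg\rangle$. With $\Pi=SS^*$, we have $S(B+1/N)^pS^*=(\Pi B\Pi)^p$ for $p\geq1$. Since $\Pi g=g-\langle1,g\rangle1$, it follows that
\[
\cE_p(g_{r+1})+N^{-1}\cE_{p-1}(g_{r+1})\leq\cE_p(g_r)+C_p\sum_{a+a'\leq p}|\langle L^a1,g_r\rangle|\,|\langle L^{a'}1,g_r\rangle| .
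\]
When $p=1$, each error term contains the factor $\langle1,g_r\rangle$. Summing in $r$ and using \eqref{smoothing}, we find
\[
I_n\leq\cE_1(g_0)+C\|g_0\|\big(\|g_0\|^2+I_n\big)^{1/2},
\]
so $I_n\lesssim\cE_1(g_0)$. For general $p$, summation now gives
\[
\cE_p(g_n)+N^{-1}\sum_{r=1}^n\cE_{p-1}(g_r)\lesssim_p\cE_p(g_0).
\]
Starting from $g_r$ in place of $g_0$, we also have $\cE_{p-1}(g_n)\lesssim_p\cE_{p-1}(g_r)$ for $r\leq n$. Hence $\cE_{p-1}(g_n)\lesssim_p(N/n)\cE_p(g_0)$. Iteration gives $\|g_{pn}\|^2\lesssim_p(N/n)^p\cE_p(g_0)$. The lemma follows on taking $g_0=L1$, since the norms decrease.
\end{proof}

We can now let the period tend to infinity.

\begin{theorem}\label{main}
Let $\alpha$ be recurrent Diophantine and let $Q_0:\bbT^2\to\bbR$ be real-analytic. Then \eqref{BO} has a global solution $Q$ with $Q(0)=Q_0$. It satisfies
\[
\sup_{t\in\bbR}|\hat Q(t,k)|\lesssim_p\langle k\rangle^{-p}\qquad\text{for every }p,
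\]
and each $\hat Q(\cdot,k)$ is an absolutely convergent sum of exponentials $c_le^{it\omega_l}$ with $\omega_l \in \bbR$. Consequently $t\mapsto Q(t)$ is bounded and almost periodic in every $H^r(\bbT^2)$.
\end{theorem}

\begin{proof}
Let $q_m$ be the periodic solution with data $Q_0(x,Mx/N)$. Put $a_m(t,k)=\hat q_m(t,k_1N+k_2M)$ when $-N/2<k_2\leq N/2$, and $a_m(t,k)=0$ otherwise. Write $\xi=k_1+k_2M/N$. Since $C_+q_m(0)=-L1$, formula \eqref{explicit} and Lemmas~\ref{expansion} and~\ref{high} give
\[
|a_m(t,k)|\lesssim_p\min\big(e^{2\sigma|\xi|-\eta|k_2|},\langle\xi\rangle^{-p}\big).
\]
For $\xi<0$ we used that $q_m$ is real. Take the first bound when $\eta|k_2|\geq4\sigma|\xi|$ and the second otherwise. This gives $|a_m(t,k)|\lesssim_p\langle k\rangle^{-p}$, uniformly in $t$ and $m$.

For fixed $k$ and large $m$, the equation reads
\[
\partial_ta_m(k)=-i\xi|\xi|a_m(k)+i\xi\sum_{k'+k''-k\,\in\,\bbZ(-M,N)}a_m(k')a_m(k'').
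\]
The terms with $k'+k''\neq k$ vanish as $m\to\infty$, and $a_m(0,k)\to\hat Q_0(k)$. By the Arzel\`a--Ascoli theorem, a subsequence converges, locally uniformly in $t$, to the Fourier coefficients of a global solution $Q$ with the stated decay.

Fix $k$. By Lemma~\ref{expansion}, $a_m(t,k)=\sum_{l\geq1}c_l^me^{it\omega_l^m}$ with $\sum_l|c_l^m|^{1/2}\lesssim_k1$. Ordering the terms by decreasing size, we have $|c_l^m|\lesssim_kl^{-2}$. Pass to a subsequence along which each $c_l^m$ converges and each $\omega_l^m$ converges in $[-\infty,\infty]$. The terms whose frequencies diverge tend to zero as distributions in $t$. The others converge to an absolutely convergent series, which must equal $\hat Q(t,k)$. With the decay in $k$, this shows that $Q$ is a uniform limit of $H^r$-valued trigonometric polynomials in $t$. The same follows for its time derivatives from the equation.
\end{proof}

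Finally, we show that the arithmetic hypothesis cannot be dropped. Here $Q_0$ and $\alpha$ are allowed to vary. Let $\mathcal A$ be the Banach space of real functions on $\bbT^2$ with $\sum_ke^{|k|}|\hat Q_0(k)|<\infty$.

\begin{proposition}\label{generic}
For a residual set of pairs $(Q_0,\alpha)\in\mathcal A\times\bbR$, no global solution with data $Q_0$ has an orbit that is precompact in $L^2(\bbT^2)$. In particular, none is almost periodic in time.
\end{proposition}

\begin{proof}
For an integer $K\geq1$, let $\mathcal F_K$ be the set of pairs having a global solution with
\[
\sum_{0<|k|\leq K}|\hat Q(t,k)|^2\geq1/K\qquad\text{for all }t.
\]
The mean and the $L^2$ norm are conserved. So every pair with nonconstant $Q_0$ and precompact orbit lies in some $\mathcal F_K$, and it suffices to show that $\mathcal F_K$ is nowhere dense.

Any nonempty open set contains a pair $(Q_0,\beta)$ with $\beta=M/N$ in lowest terms and $N>K$. Solving the periodic problem on each closed line of slope $\beta$ gives a global solution $Q$. It is smooth on $\bbT^2$, by the energy estimates for the linearized equation. The function $h(\vartheta)=\cos(N\vartheta_2-M\vartheta_1)$ is constant on these lines. By the Galilei symmetry, the solution with data $Q_0+\eps h$ is
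\[
Q^\eps(t,\vartheta)=Q\big(t,\vartheta+2t\eps h(\vartheta)(1,\beta)\big)+\eps h(\vartheta).
\]
For $0<|k|\leq K$ we have $\xi=k_1+\beta k_2\neq0$ and, with normalized Haar measure,
\[
\hat Q^\eps(t,k)=\int_{\bbT^2}Q(t,\vartheta)\,e^{-ik\cdot\vartheta}\,e^{2it\eps\xi h(\vartheta)}\,d\vartheta .
\]
Fix a small $\eps_0>0$. By the Cauchy-Schwarz inequality, $\int_0^{\eps_0}|\hat Q^\eps(t,k)|^2d\eps$ is at most $\|Q_0\|_{L^2}^2$ times the $L^2(d\vartheta\,d\vartheta')$ norm of $\int_0^{\eps_0}e^{2it\eps\xi(h(\vartheta)-h(\vartheta'))}d\eps$. This tends to zero as $t\to\infty$. So there are $t>0$ and $\eps\leq\eps_0$ with
\[
\sum_{0<|k|\leq K}|\hat Q^\eps(t,k)|^2<1/K .
\]
On $[0,t]$, the function $Q^\eps$ solves the equation with a nearby frequency $\alpha$ up to an error $O(|\alpha-\beta|)$ in $L^2$. The constants in the $L^2$ energy estimate for a difference depend only on $Q^\eps$. So the strict inequality persists for every global solution whose data and frequency are close to $(Q_0+\eps h,\beta)$. Thus our open set has a nonempty open subset disjoint from $\mathcal F_K$.
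\end{proof}

\end{document}
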